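\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\numberwithin{equation}{section}

\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathbf e}

\begin{document}
\title[No boundary blow-up at the critical exponent]{No boundary blow-up for the energy-critical heat equation on non-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Omega$ be a bounded $C^{2,\alpha}$ domain in $\R^n$, $n\ge3$, and let $u\ge0$ solve $u_t=\Delta u+u^{\frac{n+2}{n-2}}$ in $\Omega$ with zero boundary values. It has been expected that $u$ cannot blow up on $\partial\Omega$, and this is known when $\Omega$ is convex. We prove it for every such domain. In fact $u$ is bounded in a strip along $\partial\Omega$ on its whole interval of existence, finite or infinite. The bound and the width of the strip depend only on $\Omega$ and on an upper bound for the initial value. Together with an interior estimate of Wang and Wei, this shows that for $n\ge7$ finite time blow-up is of type I and complete in every such domain.
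\end{abstract}

\maketitle

\section{Introduction}

Two questions on superlinear Dirichlet problems have a common history. One asks whether positive solutions of $-\Delta u=u^p$ can become large near the boundary, and the other asks the same about $u_t=\Delta u+u^p$. On convex domains both are answered by moving planes, in the works of de Figueiredo--Lions--Nussbaum \cite{DLN} and Friedman--McLeod \cite{FM}. For the elliptic equation with $p\le\frac{n+2}{n-2}$, a Kelvin transformation in an exterior sphere then removes the convexity \cite{DLN}. The heat operator is not invariant under this transformation, and the parabolic question on non-convex domains is of a different nature.

For subcritical $p$, Giga and Kohn \cite{GK3} studied the location of blow-up points by energy methods, and Quittner \cite{Q} proved in arbitrary domains that positive solutions blow up at the rate of the ODE $u'=u^p$, called the type I rate. Fujishima and Ishige \cite{FI} gave a criterion that keeps type I blow-up away from the boundary. For supercritical $p$, boundary blow-up does occur: when $n\ge7$ and $p=\frac{n+1}{n-3}$, del Pino, Musso and Wei \cite{DMW} constructed positive solutions that blow up along a circle in a non-convex part of the boundary.

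This article concerns the critical exponent. Let $n\ge3$, let $\Omega\subset\R^n$ be a bounded domain of class $C^{2,\alpha}$, and consider
\begin{equation}\label{main}
\left\{\begin{array}{ll}
u_t=\Delta u+u^p,\quad p=\frac{n+2}{n-2},&\mbox{in }\Omega\times(0,T),\\[1mm]
u=0&\mbox{on }\partial\Omega\times(0,T),\\[1mm]
u(\cdot,0)=u_0\ge0,&u_0\in L^\infty(\Omega).
\end{array}\right.
\end{equation}
Here $T=T(u_0)\in(0,\infty]$ is the maximal existence time of the classical solution. At this exponent a solution can contain bubbles, that is, concentrated copies of the stationary solution on $\R^n$, and these can survive for arbitrarily long times \cite{CDM}. Wang and Wei \cite[Theorem 1.2]{WW} proved that if $n\ge7$ and $T<\infty$, then
\begin{equation}\label{interior}
\sup_{0<t<T}\,(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty(\Omega')}<\infty\quad\mbox{for every }\Omega'\Subset\Omega .
\end{equation}
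In \cite[\S1.3]{WW} they point out that the absence of boundary blow-up is generally believed but is known only in special cases such as convex domains. They also conjecture that the blow-up is complete. Our main result settles the boundary question in all dimensions, with uniform constants.

\begin{thm}
Let $n\ge3$, let $\Omega\subset\R^n$ be a bounded $C^{2,\alpha}$ domain and let $M>0$. There are $\delta>0$ and $C>0$, depending only on $n$, $\Omega$ and $M$, such that every solution of \eqref{main} with $0\le u_0\le M$ satisfies
\[
u(x,t)\le C\quad\mbox{whenever}\quad \operatorname{dist}(x,\partial\Omega)\le\delta,\quad 0<t<T.
\]
The case $T=\infty$ is included.
\end{thm}

Thus neither finite time blow-up nor infinite time bubbling takes place within distance $\delta$ of the boundary. This allows interior information to be used on the whole domain.

\begin{cor}\label{cor}
Let $u$ solve \eqref{main} with $T<\infty$. Suppose that $n\ge7$, or more generally that \eqref{interior} holds. Then:
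\begin{enumerate}
\item $\|u(t)\|_{L^\infty(\Omega)}\le C(T-t)^{-\frac1{p-1}}$ for $0<t<T$.
\item The blow-up is complete: for no $T_1>T$ does $u$ extend to a nonnegative distributional solution in $L^p_{loc}(\Omega\times(0,T_1))$.
\item The existence time, as a function on the nonnegative cone of $L^\infty(\Omega)$, is continuous at $u_0$.
\end{enumerate}
\end{cor}

By \cite{DMW}, the Theorem does not extend to all supercritical exponents. The recent works at the critical exponent that we know of, such as \cite{FII,KM}, deal with interior points or with the whole space. Complete blow-up goes back to Baras and Cohen \cite{BC} for subcritical $p$; see \cite{GV} for radial solutions and \cite{QS} for a survey. The Theorem does not use \cite{WW}, which enters only through \eqref{interior} in Corollary \ref{cor}. We do not address \eqref{interior} for $n\le6$, nor sign-changing solutions.

The main step is an estimate in a half ball. It has a parallel in L. Zhang's study \cite{Z} of boundary bubbling for the prescribed curvature equations, which builds on Chen--Lin \cite{CL} and Li--Zhang \cite{LZ}. In \cite{Z} a solution is compared with its Kelvin transforms, and the terms that break conformal invariance are absorbed by test functions. The outcome is a Harnack type inequality that requires no knowledge of the neighboring bubbles.

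In \eqref{main} the term that breaks the invariance is $u_t$, and we control it only in $L^2$. We therefore replace the pointwise comparison by an integral one, in which the multiplier is the derivative of the Kelvin transform with respect to the radius. The spheres are centered outside $\Omega$, and two test functions are used. The first is a small stationary solution. It accounts for everything outside a half ball, and its effect has a favorable sign. The second is a subharmonic barrier. It yields a Harnack type inequality, which bounds the field of all the bubbles inside the half ball by its normal derivative on the boundary. Together they show that energy cannot drift toward a boundary point without being dissipated, however long one waits. The weight in this estimate is modeled on Brakke's spherical barriers \cite{B}.

In Section 2 we prove the half ball estimate and deduce the Theorem and the Corollary. The Appendix contains the weighted energy estimates and the selection process that are used along the way.

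\section{Harnack type estimates near the boundary}

We write $q=\frac{n-2}2$. Then $q(p-1)=2$ and $q(p+1)=n$, and the equation is invariant under $u\mapsto r^qu(rx,r^2t)$. The energy density is
\[
e(u)=\tfrac12|\nabla u|^2-\tfrac1{p+1}u^{p+1}.
\]
We set $\ee=(0,\dots,0,1)$ and $B_r=B_r(0)$, and $\nu$ is the outer unit normal. Solutions are extended by zero outside their domains.

Fix a smooth nonincreasing function $\chi\ge0$ with $\chi(r)=2-r^2/2$ for $0\le r\le1$ and $\chi(r)=0$ for $r\ge2$. For $\ell\ge8$ let
\[
\Psi(x)=\ell^2\chi\Big(\frac{|x+\ee|}{\ell}\Big).
\]
This function is supported in $B_{3\ell}$, and its level sets are spheres centered at $-\ee$. We call a domain $D$ \emph{$(K,\eta)$-flat} if
\[
D\cap B_{2K}=\{x\in B_{2K}:x_n>\gamma(x')\},\qquad\gamma(0)=0,\quad\|\gamma\|_{C^{2,\alpha}}\le\eta .
\]

\begin{prop}\label{prop}
There are $\ell\ge8$, $K\ge10\ell$, $\eta_0>0$ and $C>0$, depending only on $n$ and $\alpha$, with the following property. Let $\eta\le\eta_0$ and let $D$ be $(K,\eta)$-flat. Let $u$ be a positive solution of $u_t=\Delta u+u^p$ in $(D\cap B_{2K})\times[t_1-1,t_2]$, classical up to $\partial D$ and vanishing there. Suppose that
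\begin{equation}\label{neck}
u\le\eta\quad\mbox{for}\quad\tfrac12\le|x|\le2K,\quad t_1-1\le t\le t_2 .
\end{equation}
Then
\begin{equation}\label{mono}
\Big[\int e(u)\Psi\,dx\Big]_{t=t_1}^{t=t_2}\le C\Big(\eta^2+\sum_{i=1}^2\int_{B_K}u(x,t_i)^2dx+\int_{t_1-1}^{t_2}\int_{B_{2K}}u_t^2\Big).
\end{equation}
\end{prop}

Nothing is assumed about the size of $u$ in $B_{1/2}$ or outside $B_{2K}$. The constant $C$ does not depend on $t_2-t_1$.

\subsection{The proof of Proposition \ref{prop}}

The constants are chosen in the order $\ell$, $K$, $\eta_0$. We write $C_n$ for constants that depend only on $n$ and $\alpha$, while $C$ may also depend on $\ell$ and $K$. Let $D_K=D\cap B_K$ and $d(x)=\operatorname{dist}(x,\partial D)$. The Dirichlet Green operator $G$ of $-\Delta$ on $D_K$ has norm at most $K^2$ on $L^\infty$ and on $L^1$. Put
\[
\omega(t)=\|u_t(t)\|_{L^2(D_K)}+\sup_{3/4\le|x|\le K}|u_t(x,t)| .
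\]
The function $u_t$ vanishes on $\partial D$ and solves the linearized equation, whose potential is bounded in the region \eqref{neck}. The local maximum principle therefore bounds the square of the last supremum by $C\int_{t-1}^t\int_{B_{2K}}u_t^2$. Hence
\begin{equation}\label{omega}
\int_{t_1}^{t_2}\omega^2dt\le C\int_{t_1-1}^{t_2}\int_{B_{2K}}u_t^2 .
\end{equation}

We shall use the notation
\[
X=-\nabla\Psi,\qquad h=\tfrac1n\operatorname{div}X,\qquad\Lambda w=X\cdot\nabla w+qhw .
\]
Where $|x+\ee|\le\ell$ we have $X=x+\ee$ and $h=1$. There $2\Lambda w$ is the derivative of the Kelvin transform of $w$ about $-\ee$ with respect to the logarithm of the radius, taken at the sphere through $x$. Moreover $|DX|+\ell|\nabla h|\le C_n$, and both $DX-hI$ and $\nabla h$ vanish outside $\{\ell/2\le|x|\le3\ell\}$. For small $\eta_0$,
\begin{equation}\label{star}
X\cdot\nu\le0\ \mbox{ on }\partial D\cap B_{3\ell},\qquad X\cdot\nu\le-\tfrac12\ \mbox{ on }\partial D\cap B_4 .
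\end{equation}

\subsubsection{Step one} We construct the first test function. On $\partial D_K$ we have $0\le u\le\eta$. By the contraction principle, for each $t\in[t_1,t_2]$ there is a unique solution $v=v(\cdot,t)$ of
\[
-\Delta v=v^p\ \mbox{ in }D_K,\qquad v=u\ \mbox{ on }\partial D_K,\qquad0<v\le2\eta\ \mbox{ in }D_K .
\]
By the implicit function theorem $v$ is $C^1$ in $t$, and $v_t$ solves the linearized problem with boundary value $u_t$. So $|v_t|\le2\omega$. Elliptic estimates up to $\partial D$ show that $v$ is $C^2$ in $\overline D\cap B_{K/2}$ and that
\begin{equation}\label{vest}
\|v\|_{C^1(D\cap B_{K/2})}\le C\eta,\qquad\|v_t\|_{C^1(D\cap B_{K/2})}\le C\omega .
\end{equation}

\begin{lem}\label{linear}
Let $b=v(\ee,t)$. If $K$ is large depending on $\ell$, and $\eta_0$ is small depending on $K$, then $|\nabla v-b\ee|\le b/4$ in $D\cap B_{4\ell}$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $v_j$ with $K_j\to\infty$ and with $\eta_j$ as small as we wish. We take $\eta_j\to0$ and $K_j^2\eta_j^{p-1}\to0$. The functions $v_j/b_j$ are positive solutions of $\Delta w+v_j^{p-1}w=0$. They vanish on $\partial D_j$ and equal $1$ at $\ee$. By the Carleson estimate \cite{CFMS} they are locally uniformly bounded. (To remove the potential, divide by a solution in $B_{K_j}$ with values in $[1,2]$.) A subsequence converges locally in $C^1$, up to the boundary, to a positive harmonic function on $\R^n_+$ that vanishes on $\partial\R^n_+$ and equals $1$ at $\ee$. This function is $x_n$, which is a contradiction.
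\end{proof}

Integrating along vertical segments we get $\frac34bd\le v\le Cb$ in $D\cap B_{3\ell}$. In $D\cap B_1$ we have $|X|\le2$ and $X\cdot\ee\ge\frac34$. Therefore
\begin{equation}\label{sign}
\Lambda v\ge0\ \mbox{ in }D\cap B_1,\qquad|\Lambda v|\le Cb\ \mbox{ in }D\cap B_{3\ell}.
\end{equation}

\subsubsection{Step two} We now fix $t$ and prove a Harnack type inequality for $\phi=u-v$. Let
\[
\beta=\|\partial_\nu\phi\|_{L^2(\partial D\cap B_4)},\qquad N=u^p-v^p-pv^{p-1}\phi .
\]
By convexity $N\ge0$.

\begin{lem}\label{harnack}
If $\eta_0$ is small depending on $\ell$ and $K$, then
\begin{gather}
|\phi|+\ell|\nabla\phi|\le C_n\ell^{2-n}\beta+C\omega\quad\mbox{for }\ell/2\le|x|\le3\ell,\label{H1}\\
|\phi|\le C(\beta+\omega)d\quad\mbox{for }1\le|x|\le3\ell,\label{H2}\\
\|\phi\|_{L^1(D_K)}+\|N\|_{L^1(D_K)}\le C(\beta+\omega).\label{H3}
\end{gather}
\end{lem}

\begin{proof}
Let $f=(u^p-v^p)_+\mathbf 1_{B_{1/2}}$ and $m=\int f$. Outside $B_{1/2}$, and wherever $u<v$, both $u$ and $v$ are at most $2\eta$. Hence
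\begin{equation}\label{phieq}
-\Delta\phi=f+V\phi-u_t\ \mbox{ in }D_K,\qquad\phi=0\ \mbox{ on }\partial D_K,
\end{equation}
with $0\le V\le C_n\eta^{p-1}$. Applying $G$ and absorbing the term with $V$ gives $\|\phi\|_{L^1}\le C(m+\omega)$. It follows that
\begin{equation}\label{split}
\phi=Gf+\phi_1,\qquad\|\phi_1\|_{L^1}\le C(\eta^{p-1}m+\omega).
\end{equation}
Here $Gf\ge0$, and $Gf\le C_nm|x|^{2-n}$ for $|x|\ge1$.

To estimate $m$ we use the second test function,
\[
\zeta(x)=\big(|x+\ee|^{2-n}-3^{2-n}\big)_+^3 .
\]
On $\overline{D_K}$ it is $C^2$, subharmonic and supported in $B_4$. It satisfies $\zeta+\Delta\zeta\le C_n$ there, and $\zeta\ge1/C_n$ on $B_{1/2}$. By \eqref{phieq} and Green's formula,
\[
\int\zeta(f+V\phi-u_t)=-\int_{\partial D}\zeta\,\partial_\nu\phi-\int\phi\,\Delta\zeta\le C_n\beta+C_n\|\phi_1\|_{L^1},
\]
because $Gf\,\Delta\zeta\ge0$. Thus $m\le C_n\beta+C(\eta^{p-1}m+\omega)$, and for small $\eta_0$
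\begin{equation}\label{mass}
m\le C_n\beta+C\omega .
\end{equation}
Since $N\le f+C|\phi|$, this proves \eqref{H3}.

For $3/4\le|x|\le K$ we have $f=0$ and $|u_t|\le\omega$. Local $C^1$ estimates for \eqref{phieq}, up to $\partial D$, now give \eqref{H2}. Finally take $\eta_0$ so small that $\ell^2V\le1$. The same estimates, rescaled by $\ell$, bound the left side of \eqref{H1} by
\[
C_n\ell^{-n}\int_{\ell/4\le|x|\le4\ell}|\phi|+C\omega\le C_n\ell^{2-n}m+C(\eta^{p-1}m+\omega).
\]
We require $C\eta_0^{p-1}\le\ell^{2-n}$ and use \eqref{mass}.
\end{proof}

\subsubsection{Step three} Define
\[
F(\phi,v)=\frac{(\phi+v)^{p+1}-v^{p+1}}{p+1}-v^p\phi
\]
and
\[
\mathcal F(t)=\int\Big(\frac12|\nabla\phi|^2-F\Big)\Psi+\frac q2\int h\phi^2 .
\]
Then $F_\phi=u^p-v^p$ and $F_v=N$, and the equation for $\phi$ reads $\Delta\phi+F_\phi=u_t$. Since $\phi_t=u_t-v_t$ vanishes on $\partial D$,
\begin{equation}\label{Fprime}
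\mathcal F'=\int u_t\Lambda\phi-\int v_t\Lambda\phi-\int\Psi u_t\phi_t-\int\Psi Nv_t .
\end{equation}
In the second integral we move the derivative from $\phi$ by parts. By \eqref{vest} and \eqref{H3}, the last three integrals are then bounded in absolute value by $C\omega(\beta+\omega)$.

For the first integral we use the Pohozaev identity. Integration by parts gives
\[
\int\Delta\phi\,\Lambda\phi=\frac12\int_{\partial D}|\partial_\nu\phi|^2X\cdot\nu-\mathcal R,
\]
where
\[
\mathcal R=\int(DX-hI)(\nabla\phi,\nabla\phi)+q\int\phi\,\nabla h\cdot\nabla\phi .
\]
The function $F$ is homogeneous of degree $p+1$, so $q\phi F_\phi+qvF_v=nF$. As $F=0$ on $\partial D$,
\[
\int F_\phi\Lambda\phi=\int\big(X\cdot\nabla F-NX\cdot\nabla v+nhF-qhvN\big)=-\int N\Lambda v .
\]
With \eqref{star} we obtain
\begin{equation}\label{poho}
\int u_t\Lambda\phi\le-\tfrac14\beta^2+|\mathcal R|-\int N\Lambda v .
\end{equation}

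By \eqref{H1}, $|\mathcal R|\le C_n\ell^{2-n}\beta^2+C\omega^2$. By \eqref{sign}, $N\Lambda v\ge0$ in $B_1$, and $|N\Lambda v|\le CbN$ for $1\le|x|\le3\ell$. In the latter region $N\le C\eta^{p-2}\phi^2$ if $p\ge2$. If $p<2$, then $N\le Cv^{p-2}\phi^2\le C(bd)^{p-2}\phi^2$. In both cases \eqref{H2} and $b\le2\eta$ give $bN\le C\eta^{p-1}(\beta+\omega)^2$. From \eqref{Fprime} and \eqref{poho} we conclude that
\[
\mathcal F'\le\big(-\tfrac14+C_n\ell^{2-n}+C\eta^{p-1}\big)\beta^2+C\omega\beta+C\omega^2 .
\]
We now fix $\ell$ with $C_n\ell^{2-n}\le\frac1{16}$, then $K$ as in Lemma \ref{linear}, and then $\eta_0$ so small that, in addition to the earlier requirements, $C\eta_0^{p-1}\le\frac1{16}$. The result is
\begin{equation}\label{Fmono}
\mathcal F'\le C\omega^2 .
\end{equation}

It remains to compare $\mathcal F$ with the weighted energy of $u$. We have
\[
\int\Psi\nabla u\cdot\nabla v=\int u(\Psi v^p-\nabla\Psi\cdot\nabla v),\qquad F=\frac{u^{p+1}}{p+1}-v^pu+\frac{p}{p+1}v^{p+1}.
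\]
So \eqref{vest} gives $|\mathcal F-\int e(u)\Psi|\le C(\eta^2+\int_{B_K}u^2)$. Together with \eqref{omega} and \eqref{Fmono}, this proves \eqref{mono}. \qed

\subsection{The proof of the Theorem}

By comparison with the ODE there is $t_0=t_0(n,M)>0$ such that $T>4t_0$ and $u\le2M$ for $t\le4t_0$. The next lemma is proved in the Appendix.

\begin{lem}\label{basic}
There are positive constants $A,c_0,K_0,\sigma_0$, depending only on $n,\Omega,M$, such that the following holds for $3t_0\le t<T$, $0<\sigma\le\sigma_0$ and $x\in\R^n$.
\begin{enumerate}
\item[(i)] $\displaystyle\int_{t-3\sigma^2}^{t-\sigma^2}\int_{B_\sigma(x)}(|\nabla u|^2+u^{p+1})\le A\sigma^2$.
\item[(ii)] If $a\in\partial\Omega$, then $\displaystyle\int_{t_0}^{t}\int_\Omega u_t(z,t')^2e^{-\frac{|z-a|^2}{4(t-t')}}dz\,dt'\le A$.
\item[(iii)] If $u(x,t)\ge\sigma^{-q}$, then $\displaystyle\int_{t-3\sigma^2}^{t-\sigma^2}\int_{B_{K_0\sigma}(x)}u^{p+1}\ge c_0\sigma^2$.
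\end{enumerate}
\end{lem}

Suppose that the Theorem is false. Then there are solutions $u_k$ with initial values at most $M$, and points $(x_k,t_k)$ with $\operatorname{dist}(x_k,\partial\Omega)\to0$ and $u_k(x_k,t_k)\to\infty$. Let $a_k$ be a point of $\partial\Omega$ nearest to $x_k$, and set
\[
\lambda_k=\max\big\{|x_k-a_k|,\ u_k(x_k,t_k)^{-1/q}\big\}\to0 .
\]

\subsubsection{Step one} We select a scale and a time interval with small dissipation. For small $\rho\ge\lambda_k$, let $\theta_k(\rho)$ be the first time at which the maximum of $u_k$ over $\overline{B_\rho(a_k)}$ reaches $\rho^{-q}$. This time is nonincreasing in $\rho$, and $4t_0\le\theta_k(\rho)\le t_k$.

Let $\lambda_k\le\sigma\le\sigma_0$. By Lemma \ref{basic}(iii), $u_k\ge c\sigma^{-q}$ at some point of $B_{(K_0+1)\sigma}(a_k)$ and at some time not later than $t_k-\sigma^2$. Hence there are $c_1,C_1>0$ such that
\begin{equation}\label{lag}
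t_k-\theta_k(\rho)\ge c_1\rho^2\quad\mbox{for all small }\rho\ge C_1\lambda_k .
\end{equation}

Choose integers $L_k\to\infty$ so slowly that $L_k^{L_k+1}\lambda_k\to0$. For $\rho=L_k^j\lambda_k$, $1\le j\le L_k$, the intervals $[\theta_k(L_k\rho),\theta_k(\rho)]$ have disjoint interiors. We apply Lemma \ref{basic}(ii) with $a=a_k$ and $t=t_k$. For one of these values $\rho=\rho_k$, the corresponding interval contributes at most $A/L_k$ to the integral.

Now rescale by $\rho_k$, move $a_k$ to the origin and $\theta_k(L_k\rho_k)$ to time $0$, and rotate so that the inner normal at the origin is $\ee$. We keep the name $u_k$. The rescaled domains $\Omega_k$ converge to $\R^n_+$ locally in $C^{2,\alpha}$. Let $\tau_k$ be the rescaled value of $\theta_k(\rho_k)$. Then
\begin{equation}\label{ends}
u_k\le L_k^{-q}\ \mbox{ in }B_{L_k}\ \mbox{ for }t\le0,\qquad\max_{\overline{B_1}}u_k(\cdot,\tau_k)\ge1 .
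\end{equation}
By \eqref{lag}, the Gaussian factor in Lemma \ref{basic}(ii) is at least $e^{-R^2/4c_1}$ on $B_R\times[0,\tau_k]$. For negative times we use \eqref{ends} and parabolic estimates. Thus
\begin{equation}\label{diss}
\int_{-R}^{\tau_k}\int_{B_R}(\partial_tu_k)^2\to0\quad\mbox{for every }R>0 .
\end{equation}

Parts (i) and (iii) of Lemma \ref{basic} are scale invariant. So they apply to $u_k$ with any fixed $\sigma>0$ once $k$ is large. By \eqref{lag}, $u_k$ exists at least until time $\tau_k+c_1$. Using (i) with $\sigma^2=c_1$ and a covering, we get
\begin{equation}\label{loc}
\sup_{0\le s\le\tau_k}\int_{s-R}^s\int_{B_R}(|\nabla u_k|^2+u_k^{p+1})\le C(R).
\end{equation}
We have no upper bound for $\tau_k$, and none will be needed.

\subsubsection{Step two} We show that the energy density is nonnegative in the limit.

\begin{lem}\label{window}
Let $R>0$ and $\varphi\in C^1_c(\R^n)$. Let $s_k\in[0,\tau_k]$, and let $I_k\subset[s_k-R,s_k]$ be intervals of a fixed positive length. Then
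\begin{gather}
\sup_{s_k-R\le t\le s_k}\int_{B_R}u_k(x,t)^2dx\to0,\label{L2}\\
\int e(u_k)(x,s_k)\varphi\,dx-\frac1{n|I_k|}\int_{I_k}\int u_k^{p+1}\varphi\to0 .\label{avg}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{diss} and \eqref{loc}, the functions $u_k(x,s_k+t)$ are bounded in $H^1$ and in $L^{p+1}$ on bounded subsets of $\R^n\times(-\infty,0]$. Every subsequence has a further subsequence that converges there in $L^2$ and in $L^p$. The limit $U\ge0$ does not depend on $t$. It is an $H^1_{loc}$ solution of $-\Delta U=U^p$ in $\R^n_+$ with zero boundary value, and it is classical by \cite{BK}. The Liouville theorem of Gidas and Spruck \cite{GS} for the half space, valid for $1<p\le\frac{n+2}{n-2}$, gives $U=0$. With \eqref{diss}, this proves \eqref{L2}.

Next,
\[
\frac d{dt}\int e(u_k)\varphi=-\int(\partial_tu_k)^2\varphi-\int\partial_tu_k\nabla u_k\cdot\nabla\varphi .
\]
By \eqref{diss} and \eqref{loc}, the oscillation of $\int e(u_k)\varphi$ over $[s_k-R,s_k]$ tends to zero. Multiplying the equation by $u_k\varphi$ and using \eqref{L2}, we also find $\int_{I_k}\int(|\nabla u_k|^2-u_k^{p+1})\varphi\to0$. Since $\frac12-\frac1{p+1}=\frac1n$, \eqref{avg} follows.
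\end{proof}

\subsubsection{Step three} We now move the spheres. Let $\ell$, $K$ and $\Psi$ be as in Proposition \ref{prop}. For $R\ge1$ set
\[
\mathcal E_k(t,R)=\int e(u_k)(x,t)\,\Psi(x/R)\,dx,\qquad\Theta(R)=\limsup_{k\to\infty}\max_{0\le t\le\tau_k}\mathcal E_k(t,R),
\]
and let $\Theta=\sup_{R\ge1}\Theta(R)$.

By \eqref{avg} and Lemma \ref{basic}(i) with $\sigma=3\ell R$, the numbers $\Theta(R)$ are bounded independently of $R$. By \eqref{ends}, \eqref{avg} and Lemma \ref{basic}(iii) with $\sigma=1$, they are positive for large $R$. Thus $0<\Theta<\infty$. Put
\[
\epsilon=\min\Big\{\frac\Theta4,\ \frac{c_0}{2000n}\Big\}
\]
and fix $R$ with $\Theta(R)>\Theta-\epsilon$. Along a subsequence there are times $t_k''\in[0,\tau_k]$ with $\mathcal E_k(t_k'',R)\ge\Theta-\epsilon$. On the other hand $\mathcal E_k(0,R)\to0$, by \eqref{ends} and \eqref{avg}. So there are times $t_k'\in(0,t_k'')$ such that
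\begin{equation}\label{level}
\mathcal E_k(t_k',R)=\Theta-2\epsilon,\qquad\mathcal E_k(t,R)\ge\Theta-2\epsilon\ \mbox{ for }t_k'\le t\le t_k''.
\end{equation}

We claim that the $u_k$ are uniformly bounded on
\begin{equation}\label{region}
\{R/4\le|x|\le3KR\}\times[t_k'-2R^2,\,t_k''].
\end{equation}
Suppose instead that $u_k(z_k,\hat t_k)\to\infty$ along a subsequence, with $(z_k,\hat t_k)$ in this set. Let $s_k=\max\{\hat t_k,t_k'\}$ and $\sigma=R/(8K_0)$, and let $I_k=[\hat t_k-3\sigma^2,\hat t_k-\sigma^2]$. By Lemma \ref{basic}(iii),
\begin{equation}\label{extra}
\frac1{|I_k|}\int_{I_k}\int_{B_{R/8}(z_k)}u_k^{p+1}\ge\frac{c_0}2 .
\end{equation}
Choose $R'>R$ so large that $\Psi(x/R')\ge\Psi(0)-\frac1{256}$ on $B_{4KR}$, and let
\[
\varphi(x)=\Psi(x/R')-\Psi(x/R).
\]
If $x_n\ge0$, then $|x/R+\ee|$ is nonincreasing in $R$, so $\varphi(x)\ge0$. If moreover $|x|\ge R/8$, then $|x/R+\ee|^2\ge1+\frac1{64}$, so $\Psi(x/R)\le\Psi(0)-\frac1{128}$. Hence $\varphi\ge\frac1{256}$ on $\{x_n\ge0,\ R/8\le|x|\le4KR\}$. On $\Omega_k$ these two lower bounds for $\varphi$ hold up to a uniform error $o(1)$. From \eqref{loc}, \eqref{avg}, \eqref{level} and \eqref{extra} we get
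\[
\mathcal E_k(s_k,R')\ge\Theta-2\epsilon+\frac{c_0}{512n}-o(1).
\]
Then $\Theta(R')>\Theta$, which is impossible. The claim follows.

On the set \eqref{region}, $u_k$ solves a linear equation with bounded potential. By \eqref{L2} and the local maximum principle, $u_k\to0$ uniformly on
\[
\{R/2\le|x|\le2KR\}\times[t_k'-R^2,\,t_k''].
\]
Therefore Proposition \ref{prop} applies to $R^qu_k(Rx,R^2t)$ on the domain $\Omega_k/R$, with $\eta=\eta_k\to0$. By \eqref{diss} and \eqref{L2}, the right side of \eqref{mono} tends to zero. The left side equals $\mathcal E_k(t_k'',R)-\mathcal E_k(t_k',R)\ge\epsilon$. This contradiction proves the Theorem. \qed

\subsection{The proof of Corollary \ref{cor}}

Part (1) follows from the Theorem and \eqref{interior}.

Since $\overline\Omega$ is compact, there is a blow-up point $a$, and the Theorem shows that $a\in\Omega$. We use the following result of Giga and Kohn \cite{GK1}. If $p\le\frac{n+2}{n-2}$ and the type I bound holds near $a$, then as $r\to0$ the function $r^qu(a+ry,T-r^2)$ converges, locally uniformly in $y$, to $0$ or to $\kappa=(p-1)^{-1/(p-1)}$. Applying Lemma \ref{basic}(iii) at points that tend to $(a,T)$ and at which $u\to\infty$, we find
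\[
\int_{T-3\sigma^2}^{T-\sigma^2}\int_{B_{K_0\sigma}(a)}u^{p+1}\ge c_0\sigma^2\quad\mbox{for all small }\sigma .
\]
So the limit is $\kappa$.

We conclude with Kaplan's argument \cite{K}. Take $\varphi\in C_c^\infty(\R^n)$ with $\varphi\ge0$, $\int\varphi=1$ and $\Delta\varphi\ge-\frac12(\kappa/2)^{p-1}\varphi$. A mollified first Dirichlet eigenfunction of a large ball will do. Let $\bar u\in L^p_{loc}$ be a nonnegative distributional solution in $\Omega\times(0,T_1)$. For small $r$ the function
\[
Y(t)=r^{-n}\int\bar u(x,t)\,\varphi\Big(\frac{x-a}r\Big)dx
\]
is locally absolutely continuous and satisfies $Y'\ge Y^p-\frac12(\kappa/2)^{p-1}r^{-2}Y$. If $Y(T-r^2)\ge\frac\kappa2r^{-q}$, then $Y'\ge\frac12Y^p$ from that time on, and so $T_1\le T+C_nr^2$.

For an extension of $u$ this applies to all small $r$, which proves (2). For (3), fix a small $r$. By continuous dependence, a solution whose initial value is close to $u_0$ exists beyond $T-r^2$ and satisfies the same lower bound for $Y$. Its existence time therefore lies between $T-r^2$ and $T+C_nr^2$. \qed

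\section{Appendix}

Here we prove Lemma \ref{basic}. The method is that of Giga and Kohn \cite{GK1,GK2}. On a non-convex domain their boundary term has no sign and has to be estimated; compare \cite{MTZ} for subcritical $p$. We fix $T'\in[3t_0,T)$. All constants depend only on $n,\Omega,M$.

\subsection{Rough bounds}

The energy $J(t)=\int_\Omega e(u)$ satisfies $J'=-\int u_t^2$ and $J(t_0)\le C$. Moreover
\begin{equation}\label{levine}
\frac12\frac d{dt}\int u^2=-2J+\frac2n\int u^{p+1}\ge-2J+c\Big(\int u^2\Big)^{\frac{p+1}2}.
\end{equation}
Let $t_0\le t<T'$ and $r=\min\{1,\sqrt{T'-t}\}$. Since $\int u^2$ stays finite on $[t,t+r^2]$, \eqref{levine} forces $J(t)\ge-Cr^{-n}$ and $\int u(t)^2\le Cr^{2-n}$. Using the identity in \eqref{levine} once more, we obtain
\begin{equation}\label{rough}
\int_{t_0}^t\int u_t^2\le Cr^{-n},\qquad P(t)\le C\Big(r^{2-n}+\int u_t^2\Big),
\end{equation}
where $P(t)=\int_\Omega(u^2+|\nabla u|^2+u^{p+1}+u_t^2)$.

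\subsection{The weighted energy and the proof of (i)}

For $x_0\in\overline\Omega$ let
\[
w(y,s)=r^qu(x_0+ry,T'-r^2),\qquad r=e^{-s/2},\quad y\in\Omega_s=(\Omega-x_0)/r .
\]
Then $w_s+\frac12y\cdot\nabla w+\frac q2w=\Delta w+w^p$. We write $g=e^{-|y|^2/4}$, and $\|\cdot\|$ denotes the norm of $L^2(g\,dy)$. Set
\[
E(s)=\int\Big(e(w)+\frac q4w^2\Big)g,\qquad B(s)=r\int_{\partial\Omega_s}|y|^2|\nabla w|^2g .
\]
The identities of Giga and Kohn \cite{GK2} are
\begin{gather}
\frac12\frac d{ds}\|w\|^2=\int ww_s\,g=-2E+\frac2n\int w^{p+1}g,\label{gk1}\\
E'=-\|w_s\|^2-\frac14\int_{\partial\Omega_s}(y\cdot\nu)|\nabla w|^2g .\label{gk2}
\end{gather}
By the exterior ball condition $y\cdot\nu\ge-Cr|y|^2$, so $E'\le-\|w_s\|^2+CB$. From \eqref{gk1} and Young's inequality,
\begin{equation}\label{coer}
\int(|\nabla w|^2+w^2+w^{p+1})g\le C(1+E_++\|w_s\|^2).
\end{equation}

To estimate $B$, take $Z\in C^1(\overline\Omega;\R^n)$ with $Z=\nu$ on $\partial\Omega$, and let $W(y)=Z(x_0+ry)|y|^2g$. The Rellich identity
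\[
\frac12\int_{\partial\Omega_s}|\nabla w|^2W\cdot\nu=\int\Big((\Delta w+w^p)W\cdot\nabla w+DW(\nabla w,\nabla w)-e(w)\operatorname{div}W\Big)
\]
gives
\[
B\le Cr\int(1+|y|)^3(w_s^2+|\nabla w|^2+w^2+w^{p+1})g .
\]
On $\{|y|\le r^{-1/6}\}$ we use \eqref{coer}. The remaining region contributes at most
\[
\xi(s)=Cr^{-C}e^{-r^{-1/3}/4}P(T'-r^2),
\]
and $\int_s^\infty\xi\le Ce^{-s}$ by \eqref{rough}. Hence
\begin{equation}\label{Best}
B\le Ce^{-s/4}(1+E_++\|w_s\|^2)+\xi .
\end{equation}

So there is $s_0=s_0(n,\Omega,M)$ such that for $s\ge s_0-1$
\[
E'\le-\tfrac12\|w_s\|^2+Ce^{-s/4}(1+E_+)+C\xi .
\]
By \eqref{rough}, $E\le C$ at some point of $[s_0-1,s_0]$. Gronwall's inequality gives $E\le C$ on $[s_0,\infty)$, and then
\begin{equation}\label{quasi}
E(s')+\frac12\int_s^{s'}\|w_s\|^2\le E(s)+C_2e^{-s/4}\quad\mbox{for }s_0\le s\le s'.
\end{equation}
By \eqref{gk1} and \eqref{quasi}, on $[s,\infty)$ the derivative of $\|w\|^2$ is at least $c\|w\|^{p+1}-4(E(s)+C_2e^{-s/4})$. Since $\|w\|$ stays finite, it follows that
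\begin{equation}\label{lower}
c\|w(s)\|^{p+1}\le4\big(E(s)+C_2e^{-s/4}\big)\quad\mbox{for }s\ge s_0 .
\end{equation}
In particular $E$ is bounded below. Now \eqref{coer}, \eqref{Best} and \eqref{quasi} yield
\begin{equation}\label{final}
\int_{s_0}^\infty(\|w_s\|^2+B)\,ds\le C,\qquad\int_s^{s+2}\int(|\nabla w|^2+w^{p+1})g\le C\quad(s\ge s_0).
\end{equation}
For (i) we may assume that $B_\sigma(x)$ meets $\Omega$. We choose $x_0$ in the intersection and apply the second bound with $T'=t$.

\subsection{The proof of (ii)}

Let $x_0=a\in\partial\Omega$, so that $|y\cdot\nu|\le Cr|y|^2$ on $\partial\Omega_s$. Multiplying the equation for $w$ by $wg$, by $|y|^2wg$ and by $(y\cdot\nabla w)g$, we get
\begin{align*}
\int w_sw\,g&=\int\Big(-|\nabla w|^2-\frac q2w^2+w^{p+1}\Big)g,\\
\int w_s|y|^2w\,g&=\int\Big(-|y|^2|\nabla w|^2+nw^2-\frac n4|y|^2w^2+|y|^2w^{p+1}\Big)g,\\
\int w_s(y\cdot\nabla w)g&=\int\Big(q-\frac{|y|^2}4\Big)|\nabla w|^2g-\int\Big(n-\frac{|y|^2}2\Big)\Big(\frac{w^{p+1}}{p+1}-\frac q4w^2\Big)g\\
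&\quad+\frac12\int_{\partial\Omega_s}(y\cdot\nu)|\nabla w|^2g .
\end{align*}
We add these identities with the coefficients $q$, $-\frac q{2n}$ and $1$. Because $p$ is critical, all the terms with $w^2$ and $w^{p+1}$ cancel, and
\begin{equation}\label{gkpoho}
\begin{split}
\frac1{2n}\int|y|^2|\nabla w|^2g&=\frac12\int_{\partial\Omega_s}(y\cdot\nu)|\nabla w|^2g\\
&\quad-\int w_s\Big(y\cdot\nabla w+qw-\frac q{2n}|y|^2w\Big)g .
\end{split}
\end{equation}

We also have, after enlarging $s_0$,
\begin{equation}\label{hardy}
\int(1+|y|^4)w^2g\le C\int|y|^2|\nabla w|^2g .
\end{equation}
Indeed, integrating $\operatorname{div}(|y|^2w^2g\,y)$ shows that the left side is at most $C\int|y|^2|\nabla w|^2g+C\int_{B_{R_0}}w^2$, with $R_0=R_0(n)\ge2$. By the exterior ball condition, $w$ vanishes on a unit ball whose boundary contains the origin. So Poincar\'e's inequality bounds the integral of $w^2$ over $B_{R_0}\setminus B_{1/4}$ by that of $C|y|^2|\nabla w|^2$. The integral over $B_{1/4}$ is then bounded by applying Hardy's inequality $\int\psi^2\le\frac4{n^2}\int|y|^2|\nabla\psi|^2$ to $w$ times a cutoff function.

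By \eqref{gkpoho} and \eqref{hardy}, $\int(|y|^2|\nabla w|^2+w^2)g\le C(\|w_s\|^2+B)$. Therefore \eqref{final} gives
\[
\int_{T'-e^{-s_0}}^{T'}\int_\Omega u_t^2\,e^{-\frac{|z-a|^2}{4(T'-t')}}dz\,dt'=\int_{s_0}^\infty\Big\|w_s+\frac12y\cdot\nabla w+\frac q2w\Big\|^2ds\le C .
\]
The earlier times are covered by \eqref{rough}. Taking $T'=t$ proves (ii).

\subsection{The selection process and the proof of (iii)}

We take $\sigma_0$ so small that $\sigma_0^2\le t_0$ and $\sigma_0^{-q}>2M$. Then the hypothesis of (iii) implies $t>4t_0$. Following Schoen's selection process, in the form given in \cite{Z}, we maximize
\[
\big(\sigma-|x'-x|-\sqrt{t-t'}\,\big)_+^q\,u(x',t')\quad\mbox{over }x'\in\overline\Omega,\ t'\le t .
\]
The maximum is at least $1$. Let $(x_0,T')$ be a maximum point and write $u(x_0,T')=\lambda^{-q}$. Then $\lambda\le\sigma-|x_0-x|-\sqrt{t-T'}$. By maximality,
\[
u(x',t')\le2^q\lambda^{-q}\quad\mbox{if }t'\le T'\mbox{ and }|x'-x_0|+\sqrt{T'-t'}\le\lambda/2 .
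\]
By H\"older estimates up to the boundary, $u\ge\frac12\lambda^{-q}$ on $B_{c\lambda}(x_0)\times[T'-c^2\lambda^2,T']$ for some $c\in(0,1)$.

Let $w$ be the rescaled function centered at $(x_0,T')$. We have shown that $\|w\|$ is bounded below by a positive constant at $r=c\lambda$. By \eqref{lower} and \eqref{quasi}, if $\sigma_0$ is small, then
\[
E(s)\ge c_2>0\quad\mbox{for all }s\in S:=\{s:\sigma^2\le e^{-s}\le2\sigma^2\}.
\]
We multiply \eqref{gk1} by a fixed bump function translated into $S$, and integrate. This bounds $\int_S\int(w^2+w^{p+1})g$ from below. By H\"older's inequality, $\int_S\int w^{p+1}g\ge c_3>0$.

By (i), the integral of $w^{p+1}$ over $B_1(z)\times S$ is bounded uniformly in $z\in\R^n$. So for a large fixed $K_1$, the region $|y|\ge K_1$ contributes at most $c_3/2$. Finally $|x_0-x|\le\sigma$ and $[T'-2\sigma^2,T'-\sigma^2]\subset[t-3\sigma^2,t-\sigma^2]$. Returning to the variables $(x,t)$, we obtain (iii) with $K_0=2K_1+1$. \qed

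\end{document}
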